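\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage{natbib}
\usepackage[margin=1.25in]{geometry}
\newtheorem{assm}{Assumption}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{obs}{Observation}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}
\title{Information Aggregation and Its Speed in Auctions with Costly Information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a uniform-price auction of $k$ objects with a common value to $n$ bidders who decide what to learn at a cost. The distribution of the value is arbitrary, and there are no noise traders. For a class of costs that includes mutual information, the price converges to the value along a sequence of symmetric equilibria if and only if both $k$ and $n-k$ diverge. Thus the double largeness theorem of Pesendorfer and Swinkels survives costly learning. The speed of convergence does not. When the value has a density, the root mean squared pricing error in every symmetric equilibrium is of exact order $m^{-1/6}$, where $m=k(n-k)/n$, and total spending on information is of exact order $m^{1/3}$. When supply is proportional to the number of bidders, we also obtain the exact exponent for every power cost. The results allow for bid grids of any sufficiently small mesh, on which we prove that equilibria exist. A little uncertainty about supply extends aggregation to all Nash equilibria.
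\end{abstract}

\section{Introduction}\label{sec_intro}
The idea that competitive bidding turns dispersed information into an accurate price is central to auction theory \citep{wilson, milgrom79, ps}. It is also exposed to a well-known objection: an accurate price leaves no reward to those who pay for the information \citep{gs}. This paper asks when auction prices become accurate if all information must be paid for, and how fast they do so.

Our starting point is that bidders control how much they learn and what they learn about. A bidder who won't pay for a full appraisal may still pay for a faint hint, and many faint hints can add up. Whether they do is an equilibrium question. \cite{jackson} shows that they don't when information carries a fixed cost. \cite{ae} show that they can, and characterize the limiting price in terms of the cost of information. To our knowledge, their analysis is confined to two possible values and to supply that grows in proportion to the number of bidders. The problem has remained open in the setting of \cite{ps}, which has a continuum of values and arbitrary supply, and so has the rate of convergence.

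We work with the standard uniform-price auction. There are $k$ identical objects and $n$ bidders with unit demand. Each bidder covertly acquires a signal and submits a bid, and the $k$ highest bidders pay the highest losing bid. Since signals are chosen freely, they need not satisfy the monotone likelihood ratio property, and there is no formula for equilibrium bids. We therefore derive inequalities that all symmetric equilibria must obey.

Our main result concerns costs that are quadratic for faint signals, such as mutual information. Let $m=k(n-k)/n$. Every symmetric equilibrium has a root mean squared pricing error of order at most $m^{-1/6}$, whatever the distribution of the value. If the value has a density, then no symmetric equilibrium does better. If $m$ stays bounded, then the error stays bounded away from zero. By comparison, the error is of order $m^{-1/2}$ in regular models with exogenous signals and proportional supply \citep{hs}.

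To see where the exponent comes from, let $s$ denote the pricing error. Bidders' spending on information is financed by the spread between the lowest winning bid and the highest losing bid. The spread is an integral of pivot probabilities, and it limits total spending to the order of $s\sqrt{m}$. Meanwhile, an order statistic of the bids can track the value with error $s$ only if total spending is of order $1/s^2$ or more. The two requirements meet at $s=m^{-1/6}$. That equilibria actually attain this bound follows from two deviations. One buys a faint binary signal and follows its recommendation. The other buys nothing and bids at random. If neither is profitable, then the price must be close to the value.

\subsection{Related literature}
\paragraph{Large auctions with exogenous information} \cite{ps} identify \emph{double largeness}, i.e., $k\to\infty$ and $n-k\to\infty$, as the condition for aggregation with boundedly informative, monotone signals. \cite{kremer} derives limit results from the vanishing of bidders' rents, an idea that we use in a quantitative form. \cite{hs} obtain convergence rates, and \cite{ms} study signals that are not monotone.

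\paragraph{Auctions with information acquisition} The question of price convergence under costly learning goes back to \cite{milgrom81} and \cite{matthews}. \cite{kk} study flexible learning in single-object auctions. The closest paper to ours is \cite{ae}, who prove in their setting that a posterior-separable cost yields aggregation if and only if it is differentiable at the prior. The insight that the marginal cost of faint signals is decisive in large auctions is theirs, and it has a counterpart for elections in \cite{martinelli}. We add arbitrary value distributions, arbitrary supply, bounds for finite markets, and exact rates. We also show that differentiability is not necessary once there are three or more values.

\paragraph{Costly information in asset markets} Other responses to \cite{gs} rely on noise traders \citep{gu}, private values \citep{vives}, or trading against a market scoring rule \citep{gm}. None of these is present here.

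\paragraph{Rational inattention} Our leading cost function is that of \cite{sims}. It belongs to the posterior-separable class of \cite{cdl} and to the $f$-information family of \cite{bdp}. Our existence proof builds on the optimality conditions of \cite{mm} and \cite{bdp}, which we verify directly.

\section{Model}\label{sec_model}
\subsection{Setup}
There are $n\geq 2$ risk-neutral bidders with unit demand and $k\in\{1,\dots,n-1\}$ identical objects. A state $\omega$ is drawn from a standard Borel probability space $(\Omega,\pi)$. Each object is worth $V=V(\omega)\in[0,1]$ to every bidder, and $\mathrm{Var}(V)>0$. Write
\[
\kappa=\frac{k}{n},\qquad w=\kappa(1-\kappa),\qquad m=nw=\frac{k(n-k)}{n}.
\]
We call $m$ the \emph{market size}. It lies between $\min\{k,n-k\}/2$ and $\min\{k,n-k\}$, so $m\geq 1/2$, and double largeness means $m\to\infty$. The set of bids is either $B=\{0,\Delta,2\Delta,\dots,1\}$ for some \emph{tick size} $\Delta>0$, or $B=[0,1]$, in which case we put $\Delta=0$.

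A \emph{signal} $\Pi$ is a Markov kernel that assigns to each state a distribution $\Pi_\omega$ on a standard Borel space of realizations. It costs $C(\Pi)\in[0,\infty]$, and uninformative signals are free. A lottery over signals is regarded as a signal that also reports the outcome of the lottery, and its cost is the expected cost.

The timing is as follows.
\begin{enumerate}
\item Bidders choose signals simultaneously and covertly.
\item Each bidder observes her realization and submits a bid, possibly at random. Realizations are independent conditional on $\omega$.
\item The $k$ highest bidders win, with ties broken uniformly at random. Each winner pays the $(k+1)$th highest bid, denoted by $P$.
\end{enumerate}

Unless otherwise stated, an \emph{equilibrium} is a symmetric Nash equilibrium. Bids need not be pure or monotone. Our object of interest is the \emph{pricing error}
\[
s=\left(\E[(P-V)^2]\right)^{1/2}.
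\]

\subsection{Key assumptions}
\paragraph{Faint signals} Let $g$ be a continuous, strictly increasing map of $[0,1]$ onto itself, and let $\bar g=\E[g(V)]$. For $\kappa\in(0,1)$ and $\tau\in(0,1/2]$, the \emph{test signal} $\Pi^g_{\kappa,\tau}$ recommends ``buy'' with probability
\[
\kappa+\kappa(1-\kappa)\,\tau\,\left(g(V(\omega))-\bar g\right)
\]
and ``pass'' otherwise. We drop the superscript when $g$ is the identity.

\paragraph{Information costs} For a signal $\Pi$, let $\bar\Pi=\int\Pi_\omega\,d\pi$ be the unconditional distribution of its realization. Let $h^2(\mu,\mu')=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$ be the squared Hellinger distance, and put $H(\Pi)=\int h^2(\Pi_\omega,\bar\Pi)\,d\pi$.

\begin{assm}\label{assm}
There are $\Lambda,\lambda>0$ such that (i) $C(\Pi_{\kappa,\tau})\leq\Lambda\kappa(1-\kappa)\tau^2$ for all $\kappa$ and $\tau$; (ii) $C(\Pi)\geq\lambda H(\Pi)$ for all $\Pi$.
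\end{assm}

Part (i) says that one family of faint signals has at most a quadratic cost. It is all that we need for upper bounds on the pricing error. Part (ii) says that no signal is cheaper than quadratic, and it is all that we need for lower bounds.

The main examples are the \emph{$f$-information costs}
\[
C_f(\Pi)=\int D_f(\Pi_\omega\,\|\,\bar\Pi)\,d\pi,\qquad D_f(\mu\,\|\,\mu')=\int f\left(\frac{d\mu}{d\mu'}\right)d\mu',
\]
where $f:[0,\infty)\to[0,\infty)$ is continuous and convex with $f(1)=0$, and $D_f=\infty$ if the density does not exist. By Bayes' rule, $d\Pi_\omega/d\bar\Pi$ is the density of the posterior relative to the prior, so these costs are posterior separable.

\begin{obs}\label{obs_cost}
If $f$ is twice differentiable at $1$ with $f''(1)>0$, then $C_f$ satisfies Assumption \ref{assm}. If $C$ is $\lambda$ times mutual information, then the assumption holds with $\Lambda=\lambda$.
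\end{obs}

Proofs that do not appear in the main text are in the appendices.

\section{Analysis}\label{sec_analysis}
Section \ref{sec_benchmark} compares equilibrium payoffs with those of an uninformed bidder. Section \ref{sec_deviations} relates the pricing error to the spread between bids. Section \ref{sec_main} states the main theorem, and Section \ref{sec_cs} varies market size and information costs.

We need some notation. Let $Q$ be the $k$th highest bid, and call
\[
\Gamma=\E[Q-P]
\]
the \emph{spread}. Fix a bidder, let $Y$ be the $k$th highest of her opponents' bids, and put $R=V-Y$. She wins if she bids above $Y$ and loses if she bids below $Y$. Moreover, $Y=P$ if she wins and $Y=Q$ if she loses, so her gain from winning is $R$. Let $c$ denote her equilibrium spending on information.

\subsection{Benchmark}\label{sec_benchmark}
A bidder can obtain roughly her equilibrium share of the objects without learning anything, by bidding $1$ with probability $\kappa$ and $0$ otherwise. The drawback is that she may push the price up. Her spending on information cannot exceed the cost of that drawback.

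\begin{lem}\label{lem_rent}
The equilibrium payoff is $U=\kappa\E[R]+w\Gamma-c$. Moreover, $c\leq w\Gamma$ and $0\leq\E[V-P]\leq\Gamma$.
\end{lem}

\begin{proof}
By symmetry, $U=\kappa\E[V-P]-c$ and $\E[Y]=\kappa\E[P]+(1-\kappa)\E[Q]$. The second identity gives $\E[V-P]=\E[R]+(1-\kappa)\Gamma$, and the formula for $U$ follows.

A bid of $1$ can lose only if $Y=1$, in which case $R\leq0$. A bid of $0$ can win only if $Y=0$, in which case $R\geq0$. Hence, in every realization,
\begin{equation}\label{eq_extreme}
\text{bidding $1$ earns at least $R$, and bidding $0$ earns at least $0$.}
\end{equation}
The benchmark strategy therefore gives $U\geq\kappa\E[R]$, i.e., $c\leq w\Gamma$. Always bidding $0$ gives $U\geq0$, so $\E[V-P]\geq0$. Always bidding $1$ gives $\E[R]\leq\kappa\E[R]+w\Gamma$, so $\E[R]\leq\kappa\Gamma$ and $\E[V-P]\leq\Gamma$.
\end{proof}

\subsection{Pricing error and spread}\label{sec_deviations}
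We now perturb the benchmark strategy in two ways. The first makes the bidder win more often when $V$ is high, which requires a test signal. The second makes her win more often when $Y$ is low, which requires only a random bid. The gains from the two perturbations add up to a measure of the distance between $V$ and $Y$. Let $\delta_g=\max\{|g(x)-g(y)|:|x-y|\leq\Delta\}$.

\begin{lem}\label{lem_deviation}
In any equilibrium, for every $g$ and every $\tau\in(0,1/2]$,
\begin{equation}\label{eq_key}
\E\left[(V-Y)(g(V)-g(Y))\right]\leq\Gamma+\frac{\Gamma}{\tau}+\frac{C(\Pi^g_{\kappa,\tau})}{w\tau}+\delta_g\,\E|R|.
\end{equation}
Under Assumption \ref{assm}(i), it follows that
\begin{equation}\label{eq_error}
s^2\leq22\,\Gamma+8\sqrt{\Lambda\Gamma}+2\Delta^2.
\end{equation}
\end{lem}

So a small spread forces an accurate price. The next lemma provides a link in the opposite direction. Define
\[
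S_\omega^2=\E\left[\max\{(P-V)^2,(Q-V)^2\}\mid\omega\right]\quad\text{and}\quad S^2=\E[S_\omega^2].
\]

\begin{lem}\label{lem_spread}
Under any symmetric strategy profile,
\[
\Gamma\leq\frac{32S}{\sqrt m},\qquad S\leq2s+\frac{32}{\sqrt m},\qquad\text{and}\qquad\Gamma\leq(6s)^{1/3}.
\]
\end{lem}

The reason is that a number $p$ lies between $P$ and $Q$ when exactly $k$ bids exceed it. This is the event that a vote on $p$ is decided by one ballot, and its probability is at most of order $m^{-1/2}$. It is much smaller unless $p$ is within about $S_\omega$ of the value.

Our last lemma asks how much information an accurate price requires. If $V$ has a density, fix $\ell>0$ such that every Borel set that contains $V$ with probability at least $1/2$ has Lebesgue measure at least $\ell$.

\begin{lem}\label{lem_information}
Under Assumption \ref{assm}(ii), the following hold in any equilibrium.
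\begin{enumerate}[(i)]
\item $\mathrm{Var}(V)\leq s^2+\sqrt{nc/\lambda}$.
\item If $V$ has a density, $m\geq16$, and $S\leq\min\{\lambda/1024,\ \ell/352\}$, then $S>0$ and
\[
nc\geq\frac{\lambda}{512}\left(\frac{\ell}{88S}\right)^2.
\]
\end{enumerate}
\end{lem}

Part (ii) exploits the fact that the price is an order statistic. An accurate price needs a thick supply of bids around the true value. Poorly informed bidders cannot tell where the value is, so they must supply such bids around most possible values. Moving the price through all of these bids then takes a large shift in demand across states, and this shift is costly.

\subsection{Information aggregation}\label{sec_main}
Combining the lemmas yields our main result.

\begin{thm}\label{thm}
Suppose Assumption \ref{assm} holds.
\begin{enumerate}[(i)]
\item There is a universal constant $K$ such that, for all $n$, $k$, and $\Delta$, every equilibrium satisfies
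\[
s\leq K\left(\Lambda^{1/3}m^{-1/6}+m^{-1/2}+\Delta\right).
\]
\item Suppose $V$ has a density. There are a universal constant $K'>0$ and a number $m_0=m_0(\lambda,\ell)$ such that, for all $m\geq m_0$ and all $\Delta$, every equilibrium satisfies
\[
s\geq K'\ell^{2/3}\lambda^{1/3}m^{-1/6}.
\]
\item Fix $(\Omega,\pi,V,C)$. Take any sequence of auctions with $\Delta\to0$ and any equilibria of these auctions. Then $P-V\to0$ in probability if and only if $k\to\infty$ and $n-k\to\infty$.
\end{enumerate}
\end{thm}

The theorem places no restriction on $k/n$. When the cost is $\lambda$ times mutual information and ticks are negligible, the two bounds agree in their dependence on $\lambda$ as well: the error in a large market is within constant factors of $\lambda^{1/3}m^{-1/6}$.

The next proposition guarantees that there are equilibria to which the theorem applies.

\begin{prop}\label{prop_existence}
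An equilibrium exists for all $n$, $k$, and $\Delta>0$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\pi$ is atomless, and $C=C_f$ with $f$ strictly convex and $f(x)/x\to\infty$ as $x\to\infty$.
\item $\Omega$ is finite, and $C$ is the expectation of a continuous convex function of the posterior that vanishes at the prior.
\end{enumerate}
\end{prop}

Case (i) covers mutual information, and $\pi$ is automatically atomless when $V$ has a density. Thus for $0<\Delta\leq m^{-1/6}$, equilibria exist and all of them have an error of exact order $m^{-1/6}$.

\subsection{Comparative statics}\label{sec_cs}
We write $x\asymp y$ if $x/y$ lies between two positive constants in all equilibria of all sufficiently large markets. The constants may depend on the prior and the cost function.

Our first result describes how spending on information responds to market size.

\begin{prop}\label{prop_spending}
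Suppose Assumption \ref{assm} holds, $V$ has a density, and $\Delta\leq m^{-1/6}$. Then $nc\asymp m^{1/3}$ and $\Gamma\asymp m^{-2/3}$.
\end{prop}

This is how the auction escapes the objection of \cite{gs}. The expected discount $\E[V-P]$ on each object vanishes, and so does each bidder's spending. Yet total spending grows without bound.

Our second result varies the curvature of the cost function. Proposition \ref{prop_existence} applies to these costs too.

\begin{prop}\label{prop_power}
Let $C=C_f$ with $f(x)=|x-1|^\alpha$ and $\alpha>1$, and put $\gamma=\frac{\alpha-1}{2(\alpha+1)}$. Suppose $V$ has a density, $k/n$ stays in a fixed compact subset of $(0,1)$, and $\Delta\leq m^{-\gamma}$. Then $s\asymp m^{-\gamma}$.
\end{prop}

The exponent equals $1/6$ at $\alpha=2$. It tends to $1/2$, the exponent for exogenous signals, as $\alpha\to\infty$, and it tends to zero as $\alpha\to1$.

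\section{Extensions}\label{sec_extensions}
\paragraph{General costs} Aggregation itself needs much less than Assumption \ref{assm}. Let $\TV$ denote total variation distance, and put $T(\Pi)=\int\TV(\Pi_\omega,\bar\Pi)\,d\pi$.

\begin{prop}\label{prop_general}
\begin{enumerate}[(i)]
\item Suppose that for some $g$,
\[
\lim_{\tau\to0}\ \sup_{\kappa\in(0,1)}\frac{C(\Pi^g_{\kappa,\tau})}{\kappa(1-\kappa)\tau}=0.
\]
Then $s\to0$ along every sequence of equilibria with $m\to\infty$ and $\Delta\to0$.
\item Suppose $C\geq\lambda T$ for some $\lambda>0$. Then $s$ is bounded away from zero over all $n$, $k$, $\Delta$, and all equilibria.
\end{enumerate}
\end{prop}

Part (ii) covers a fixed cost of becoming informed, as in \cite{jackson}. Part (i) says that a zero marginal cost in a single increasing direction is enough. To illustrate, let $\Omega$ consist of finitely many values, at least three, all with positive probability. Add to mutual information the expected distance of the posterior from the line through $\pi$ with direction $(V-\E[V])\pi$. The resulting cost is posterior separable and is not differentiable at the prior. The added term vanishes on the test signals $\Pi_{\kappa,\tau}$, so Assumption \ref{assm} holds, equilibria exist on every grid, and information is aggregated under double largeness.

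\paragraph{Asymmetric equilibria} With fixed supply, symmetry cannot be dropped: it is a Nash equilibrium for $k$ uninformed bidders to bid $1$ and for the others to bid $0$. Slight uncertainty about supply, a device used by \cite{swinkels} for private values, removes such equilibria.

Let the supply $\tilde k\in\{1,\dots,n-1\}$ be drawn independently after bids are submitted. Put $\kappa=\E[\tilde k]/n$, $w=\kappa(1-\kappa)$, and
\[
\xi=\frac{1}{w}\left(\max_j\Prob(\tilde k=j)+\E\left|\frac{\tilde k}{n}-\kappa\right|\right).
\]

\begin{prop}\label{prop_nash}
Suppose each bidder has her own cost function, and all of them satisfy Assumption \ref{assm}(i) with the same $\Lambda$. Then every Nash equilibrium satisfies $s^2\leq22\xi+8\sqrt{\Lambda\xi}+2\Delta^2$.
\end{prop}

For example, $\xi=O(n^{-1/2})$ if supply is uniform on the integers within $\sqrt n$ of $n/2$. Propositions \ref{prop_general} and \ref{prop_nash} are proved in Appendix \ref{sec_appendix_extensions}.

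\section{Concluding remarks}
With smooth information costs, large auctions aggregate information under the same condition as with free signals, but much more slowly. Two questions are left unanswered. Our bounds hold for a continuum of bids, but we prove existence only for positive tick sizes. And our upper bound holds for all value distributions, whereas the matching lower bound uses a density, so convergence may be faster when the value is discrete.

\appendix
\numberwithin{equation}{section}
\section{Proofs}
\subsection{Useful observations and their proofs}

\paragraph{Proof of Observation \ref{obs_cost}} Since $f$ is minimized at $1$, $f(x)/(x-1)^2\to f''(1)/2$ as $x\to1$. Hence $f(x)\leq\Lambda(x-1)^2$ on $[1/2,3/2]$ for some $\Lambda$. The two realizations of $\Pi_{\kappa,\tau}$ have unconditional probabilities $\kappa$ and $1-\kappa$. Their likelihood ratios are $1+(1-\kappa)\tau(V-\E[V])$ and $1-\kappa\tau(V-\E[V])$, both of which lie in $[1/2,3/2]$. Therefore
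\[
C_f(\Pi_{\kappa,\tau})\leq\Lambda\left[\kappa(1-\kappa)^2+(1-\kappa)\kappa^2\right]\tau^2=\Lambda\kappa(1-\kappa)\tau^2.
\]
By convexity, $f$ is positive away from $1$ and grows at least linearly. So $f(x)/(\sqrt x-1)^2$ extends to a positive continuous function on $[0,\infty)$ with a positive lower limit at infinity. Its infimum serves as $\lambda$.

Mutual information corresponds to $f(x)=x\log x-x+1$. This lies between $(\sqrt x-1)^2$ and $(x-1)^2$, because $2(1-x^{-1/2})\leq\log x\leq x-1$. \qed

\paragraph{Further observations} Under a symmetric profile, let $F_\omega$ be the distribution of a bid in state $\omega$, and let $\bar F=\int F_\omega\,d\pi$. For $p\in\mathbb R$, write $G_\omega(p)=F_\omega((p,\infty))$ and $\bar G(p)=\bar F((p,\infty))$. Let $N_p$ be the number of bids above $p$. Given $\omega$, it is binomial with parameters $n$ and $G_\omega(p)$, and
\begin{equation}\label{eq_count}
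\{N_p\geq k\}=\{Q>p\},\qquad\{N_p\leq k\}=\{P\leq p\}.
\end{equation}

We use the following standard facts. Garbling cannot increase $D_f$, $h^2$, or $\TV$. In particular, Assumption \ref{assm}(ii) implies $H(F)\leq c/\lambda$. Also, $\TV\leq h$, $h^2(\mu^{\otimes n},\mu'^{\otimes n})\leq nh^2(\mu,\mu')$, and $|\sqrt{\mu(E)}-\sqrt{\mu'(E)}|\leq h(\mu,\mu')$ for every event $E$.

Throughout the appendices, put $a=w/\sqrt m$.

\begin{obs}\label{obs_binomial}
Let $N$ be binomial with parameters $n$ and $q\in[0,1]$.
\begin{enumerate}[(i)]
\item $\Prob(N=k)\leq4m^{-1/2}\min\{\Prob(N\geq k),\Prob(N\leq k)\}^{2/3}$.
\item $\Prob(N=k)^3\leq6\,\Prob(N>k)$.
\item Let $m\geq16$. If $q\geq\kappa-a$, then $\Prob(N\geq k)>1/121$. If $q\leq\kappa+a$, then $\Prob(N\leq k)>1/121$.
\end{enumerate}
\end{obs}

\begin{proof}
The cases $q\in\{0,1\}$ are trivial. Replacing $(N,k,q)$ with $(n-N,n-k,1-q)$ leaves $m$ and $a$ unchanged, so in (i) and (iii) it suffices to treat $\Prob(N\geq k)$.

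Write $\Prob_q$ to display the parameter. Under $\Prob_\kappa$, $N$ has mean $k$ and variance $m$. Its median is $k$ because its mean is an integer \citep{kb}, and $\Prob_\kappa(N=k)\leq(2\pi m)^{-1/2}$ by Stirling's bounds \citep{robbins}. Let $\theta=\log\frac{\kappa(1-q)}{q(1-\kappa)}$. Then
\begin{equation}\label{eq_tilt}
\Prob_q(N=j)=e^{-d-\theta(j-k)}\,\Prob_\kappa(N=j),\qquad d=d(\theta)=\log\E_\kappa\left[e^{-\theta(N-k)}\right]\geq0.
\end{equation}
Setting $j=k$ shows that $d$ is $n$ times the Kullback--Leibler divergence of Bernoulli$(\kappa)$ from Bernoulli$(q)$. We have $d(0)=d'(0)=0$. For $\theta\geq0$, we also have $d''(\theta)=me^{-\theta}/(1-\kappa+\kappa e^{-\theta})^2\geq me^{-\theta}$. Hence
\begin{equation}\label{eq_d}
d\geq m\left(e^{-\theta}-1+\theta\right)\geq\frac{m\theta^2}{2+\theta}\qquad\text{for }\theta\geq0,
\end{equation}
where the second inequality is $e^{-\theta}\geq(2-\theta)/(2+\theta)$.

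Suppose $m\geq16$ and $q\leq\kappa$, and put $y=\theta\sqrt m\geq0$. By (\ref{eq_d}), $y^2\leq2d+dy/4$, so $y\leq\sqrt{2d}+d/4\leq2+d/2$. Since $\E_\kappa[(N-k)^+]\leq\sqrt m/2$ and $\Prob_\kappa(N\geq k)\geq1/2$, we have $\E_\kappa[N-k\mid N\geq k]\leq\sqrt m$. Summing (\ref{eq_tilt}) over $j\geq k$ and applying Jensen's inequality gives
\begin{equation}\label{eq_tail}
\Prob_q(N\geq k)\geq\tfrac12e^{-d-y}\geq\tfrac12e^{-2-3d/2}.
\end{equation}
The outer inequality also holds for $q>\kappa$, since then $\Prob_q(N\geq k)\geq1/2$.

\emph{Part (i).} If $m<16$, then $4m^{-1/2}>1$ and the claim is immediate. Otherwise, (\ref{eq_tilt}) and (\ref{eq_tail}) give
\[
\Prob_q(N=k)\leq\frac{e^{-d}}{\sqrt{2\pi m}}\leq\frac{\left(2e^2\,\Prob_q(N\geq k)\right)^{2/3}}{\sqrt{2\pi m}}\leq\frac{4\,\Prob_q(N\geq k)^{2/3}}{\sqrt m}.
\]

\emph{Part (ii).} Let $t=\Prob_q(N=k)$. Then $\Prob_q(N=k+1)=te^{-\theta}k/(k+1)\geq te^{-\theta}/2$, so it suffices to show that $e^{-\theta}\geq t^2/e$. This is clear if $\theta\leq1$. If $\theta>1$, then (\ref{eq_d}) and $m\geq1/2$ give $t\leq e^{-d}\leq e^{-(\theta-1)/2}$, as required.

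\emph{Part (iii).} By monotonicity, we may take $q=\kappa-a$. Then $q\geq3\kappa/4$ and $1-q\geq1-\kappa$. Bounding the Kullback--Leibler divergence by the chi-squared divergence yields $d\leq na^2/(q(1-q))=w/(q(1-q))\leq4/3$. By (\ref{eq_tail}), $\Prob_q(N\geq k)\geq e^{-4}/2>1/121$.
\end{proof}

By (\ref{eq_count}) and Markov's inequality, for every $r>0$,
\begin{equation}\label{eq_markov}
\Prob(N_{V+r}\geq k\mid\omega)\leq\frac{S_\omega^2}{r^2}\qquad\text{and}\qquad\Prob(N_{V-r}\leq k\mid\omega)\leq\frac{S_\omega^2}{r^2}.
\end{equation}
Together with Observation \ref{obs_binomial}(iii), this shows that if $m\geq16$, $r>0$, and $r\geq11S_\omega$, then
\begin{equation}\label{eq_window}
G_\omega(V(\omega)+r)<\kappa-a\qquad\text{and}\qquad G_\omega(V(\omega)-r)>\kappa+a.
\end{equation}

\subsection{Proofs of lemmas}

\paragraph{Proof of Lemma \ref{lem_deviation}} By Lemma \ref{lem_rent}, no deviation earns more than $\kappa\E[R]+w\Gamma$. We proceed in three steps.

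\paragraph{Step 1.} Consider an informed deviation. The bidder acquires $\Pi^g_{\kappa,\tau}$, bids $1$ after ``buy,'' and bids $0$ after ``pass.'' Her realization is independent of $Y$ given $\omega$. By (\ref{eq_extreme}), she earns at least
\[
\kappa\E[R]+w\tau\,\E[R(g(V)-\bar g)]-C(\Pi^g_{\kappa,\tau}).
\]
Therefore
\begin{equation}\label{eq_dev1}
\E[R(g(V)-\bar g)]\leq\frac{\Gamma}{\tau}+\frac{C(\Pi^g_{\kappa,\tau})}{w\tau}.
\end{equation}

\paragraph{Step 2.} Consider an uninformed deviation. The bidder bids $1$ with probability $\kappa-w(1-\bar g)$ and $0$ with probability $1-\kappa-w\bar g$. Both numbers are nonnegative because $w\leq\min\{\kappa,1-\kappa\}$. With the remaining probability $w$, she draws a number from the distribution function $g$ and bids a nearest element of $B$.

This last bid wins if the draw exceeds $Y+\Delta/2$ and loses if the draw is below $Y-\Delta/2$. Given the state and the opponents' bids, its winning probability is thus within $\delta_g$ of $1-g(Y)$. By (\ref{eq_extreme}), the deviation earns at least
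\[
\kappa\E[R]+w\,\E[R(\bar g-g(Y))]-w\delta_g\,\E|R|.
\]
Therefore
\begin{equation}\label{eq_dev2}
\E[R(\bar g-g(Y))]\leq\Gamma+\delta_g\,\E|R|.
\end{equation}
Adding (\ref{eq_dev1}) and (\ref{eq_dev2}) gives (\ref{eq_key}).

\paragraph{Step 3.} Derive (\ref{eq_error}). Let $g$ be the identity. Since $\Delta\,\E|R|\leq(\Delta^2+\E[R^2])/2$, (\ref{eq_key}) gives
\[
\E[R^2]\leq2\Gamma+\frac{2\Gamma}{\tau}+\frac{2C(\Pi_{\kappa,\tau})}{w\tau}+\Delta^2.
\]
Since $0\leq Y-P\leq Q-P\leq1$, we have $s^2\leq2\E[R^2]+2\Gamma$. Hence
\begin{equation}\label{eq_anycost}
s^2\leq6\Gamma+4\left(\frac{\Gamma}{\tau}+\frac{C(\Pi_{\kappa,\tau})}{w\tau}\right)+2\Delta^2.
\end{equation}
Under Assumption \ref{assm}(i), the term in parentheses is at most $\Gamma/\tau+\Lambda\tau$. If $\Gamma=0$, let $\tau\to0$. If $0<4\Gamma\leq\Lambda$, then $\tau=\sqrt{\Gamma/\Lambda}$ bounds the term by $2\sqrt{\Lambda\Gamma}$. If $4\Gamma>\Lambda$, then $\tau=1/2$ bounds it by $4\Gamma$. In each case (\ref{eq_error}) follows. \qed

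\paragraph{Proof of Lemma \ref{lem_spread}} By (\ref{eq_count}), $N_p=k$ if and only if $P\leq p<Q$. Thus
\begin{equation}\label{eq_pivot}
\Gamma=\E\int_0^1\Prob(N_p=k\mid\omega)\,dp.
\end{equation}
By Observation \ref{obs_binomial}(i) and (\ref{eq_markov}), the inner integral is at most
\[
\frac{4}{\sqrt m}\int_{\mathbb R}\min\left\{1,\left(\frac{S_\omega}{|x|}\right)^{4/3}\right\}dx=\frac{32S_\omega}{\sqrt m}.
\]
Since $\E[S_\omega]\leq S$, the first inequality follows.

Next, $\max\{|P-V|,|Q-V|\}\leq|P-V|+(Q-P)$ and $\E[(Q-P)^2]\leq\Gamma$. Hence
\[
S\leq s+\sqrt\Gamma\leq s+\sqrt{32S/\sqrt m}\leq s+\frac S2+\frac{16}{\sqrt m},
\]
which is the second inequality.

Finally, for $p\geq V$, Observation \ref{obs_binomial}(ii) gives $\Prob(N_p=k\mid\omega)^3\leq6\Prob(P>p\mid\omega)$. For $p<V$, we have $\Prob(N_p=k\mid\omega)^3\leq\Prob(P\leq p\mid\omega)$. Applying Jensen's inequality to (\ref{eq_pivot}) yields $\Gamma^3\leq6\,\E|P-V|\leq6s$. \qed

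\paragraph{Proof of Lemma \ref{lem_information}} Part (i): Let $P^\circ$ be the price that results when all bids are drawn independently from $\bar F$, regardless of the state. Then $\E[(P^\circ-V)^2]\geq\mathrm{Var}(V)$. Squared errors lie in $[0,1]$, so
\[
\E[(P^\circ-V)^2]-s^2\leq\E\left[\TV(F_\omega^{\otimes n},\bar F^{\otimes n})\right]\leq\sqrt{nH(F)}\leq\sqrt{nc/\lambda}.
\]

\noindent Part (ii): If $S=0$, then $s=\Gamma=0$, and $c=0$ by Lemma \ref{lem_rent}. This contradicts Part (i), so $S>0$. Put $r=22S$ and $\eta=2\sqrt{H(F)}$, and define
\[
\Omega_0=\left\{\omega:S_\omega\leq2S\text{ and }h(F_\omega,\bar F)\leq\eta\right\}.
\]
By Markov's inequality, $\pi(\Omega_0)\geq1/2$. By Lemmas \ref{lem_rent} and \ref{lem_spread} and the bound $S\leq\lambda/1024$,
\begin{equation}\label{eq_eta}
\eta^2\leq\frac{4c}{\lambda}\leq\frac{4w\Gamma}{\lambda}\leq\frac{128aS}{\lambda}\leq\frac a8.
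\end{equation}
The rest of the proof has three steps.

\paragraph{Step 1.} Show that $\bar F$ places mass near the value of every state in $\Omega_0$. For $\omega\in\Omega_0$, let $I_\omega=(V(\omega)-r,V(\omega)+r]$. By (\ref{eq_window}), $F_\omega(I_\omega)>2a$. By (\ref{eq_eta}),
\[
\sqrt{\bar F(I_\omega)}\geq\sqrt{2a}-\sqrt{a/8}\geq\sqrt a,
\]
so $\bar F(I_\omega)\geq a$.

\paragraph{Step 2.} Add up these masses. Choose a maximal family $\omega_1,\dots,\omega_J\in\Omega_0$ whose values $v_1<\dots<v_J$ are at least $2r$ apart. By maximality, the intervals $(v_j-2r,v_j+2r)$ cover $V(\Omega_0)$. Hence $4rJ\geq\ell$, i.e.,
\begin{equation}\label{eq_J}
J\geq\frac{\ell}{88S}\geq4.
\end{equation}
Let $p=v_1+r$ and $p'=v_J-r$. The intervals $I_{\omega_2},\dots,I_{\omega_{J-1}}$ are disjoint and lie in $(p,p']$, so
\begin{equation}\label{eq_mass}
\bar G(p)-\bar G(p')\geq(J-2)a\geq Ja/2.
\end{equation}
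On the other hand, (\ref{eq_window}) gives
\begin{equation}\label{eq_cross}
G_{\omega_1}(p)\leq\kappa\leq G_{\omega_J}(p').
\end{equation}

\paragraph{Step 3.} Compare (\ref{eq_mass}) with (\ref{eq_cross}). Let $\kappa_*=\min\{\kappa,1-\kappa\}$, and note that $\eta^2\leq w\leq\kappa_*\leq2w$. If $\kappa\leq1/2$, then (\ref{eq_cross}) implies $\bar G(p)\leq(\sqrt{\kappa_*}+\eta)^2$ and $\bar G(p')\geq(\sqrt{\kappa_*}-\eta)^2$. If $\kappa>1/2$, then passing to complements gives $1-\bar G(p')\leq(\sqrt{\kappa_*}+\eta)^2$ and $1-\bar G(p)\geq(\sqrt{\kappa_*}-\eta)^2$. In both cases,
\[
Ja/2\leq\bar G(p)-\bar G(p')\leq4\eta\sqrt{2w}.
\]
Squaring gives $J^2a^2\leq128w\eta^2=512wH(F)$. Since $a^2=w/n$, we obtain $nc\geq\lambda nH(F)\geq\lambda J^2/512$. The result now follows from (\ref{eq_J}). \qed

\subsection{Proofs of theorems and propositions}

\paragraph{Proof of Theorem \ref{thm}} Part (i): If $s\leq16/\sqrt m$, there is nothing to prove. Otherwise, Lemma \ref{lem_spread} gives $S\leq4s$ and
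\begin{equation}\label{eq_feedback}
\Gamma\leq128s/\sqrt m.
\end{equation}
At least one of the three terms on the right-hand side of (\ref{eq_error}) is no smaller than $s^2/3$. By (\ref{eq_feedback}), the three possibilities imply, respectively,
\[
s\leq\frac{66\cdot128}{\sqrt m},\qquad s^3\leq\frac{576\cdot128\,\Lambda}{\sqrt m},\qquad s\leq\sqrt6\,\Delta.
\]

\noindent Part (ii): By Lemmas \ref{lem_rent} and \ref{lem_spread},
\begin{equation}\label{eq_budget}
nc\leq m\Gamma\leq32S\sqrt m.
\end{equation}
Combining this with Lemma \ref{lem_information}(ii) shows that, for $m\geq16$,
\[
S\geq\min\left\{\frac{\lambda}{1024},\ \frac{\ell}{352},\ \left(\frac{\lambda\ell^2}{2^{14}\cdot88^2}\right)^{1/3}m^{-1/6}\right\}.
\]
Once $m$ exceeds a threshold that depends only on $\lambda$ and $\ell$, the third term is the smallest and is at least $64/\sqrt m$. Lemma \ref{lem_spread} then gives $s\geq S/2-16/\sqrt m\geq S/4$.

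\medskip
\noindent Part (iii): Since $|P-V|\leq1$, convergence in probability is equivalent to $s\to0$. If $m\to\infty$, then $s\to0$ by Part (i). Conversely, Lemmas \ref{lem_rent}, \ref{lem_spread}, and \ref{lem_information}(i) give
\begin{equation}\label{eq_small}
\mathrm{Var}(V)\leq s^2+\left(\frac{m(6s)^{1/3}}{\lambda}\right)^{1/2},
\end{equation}
so $s\to0$ requires $m\to\infty$. \qed

\paragraph{Proof of Proposition \ref{prop_existence}} In both cases, garbling a signal does not raise its cost. So it suffices to consider signals whose realization is the bid itself. Let $\mathcal P$ be the set of distributions on the finite set $B$. Let $u_b(v,\sigma)\in[-1,1]$ be the expected gain from bidding $b$ when the value is $v$ and the opponents' bids are drawn independently from $\sigma\in\mathcal P$. This function is continuous.

In Case (ii), the strategy set $\mathcal P^\Omega$ is compact and convex. The cost is a sum of perspectives of a continuous convex function on a simplex, so it is continuous and convex. Payoffs are therefore continuous, and concave in the bidder's own strategy. Kakutani's theorem gives a symmetric equilibrium.

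Consider Case (i). Let $f^*(t)=\max_{x\geq0}\{tx-f(x)\}$, and let $\phi(t)$ be the unique maximizer. Both functions are continuous, $\phi$ is nondecreasing, and $\phi(0)=1$. We proceed in three steps.

\paragraph{Step 1.} Solve the problem state by state. For $v\in[0,1]$, $\nu\in\mathcal P$, and $\zeta\in[0,2]^B$, let $\Phi(v,\nu,\zeta)$ be the set of all $(x,y,\beta)\in\mathbb R^B\times\mathbb R^B\times[-3,1]$ such that $\sigma=(\nu_bx_b)_{b\in B}$ belongs to $\mathcal P$ and, for every $b$,
\[
x_b=\phi\left(u_b(v,\sigma)-\zeta_b-\beta\right),\qquad y_b=\zeta_b+f^*\left(u_b(v,\sigma)-\zeta_b-\beta\right).
\]
The correspondence $\Phi$ is uniformly bounded and has a closed graph.

To see that its values are nonempty, fix any $\sigma\in\mathcal P$ and let $\sigma'_b=\nu_b\phi(u_b(v,\sigma)-\zeta_b-\beta)$. The sum of these numbers is at least one at $\beta=-3$ and at most one at $\beta=1$, so it equals one for some $\beta$. Each term is monotone in $\beta$, so all such $\beta$ give the same $\sigma'$. The map $\sigma\mapsto\sigma'$ has a closed graph and is hence continuous. By Brouwer's theorem it has a fixed point, which yields an element of $\Phi(v,\nu,\zeta)$.

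\paragraph{Step 2.} Make the solutions consistent across states. Let $\Psi(\nu,\zeta)$ be the set of integrals of measurable selections from $\omega\mapsto\Phi(V(\omega),\nu,\zeta)$. We use the following result of \cite{aumann65, aumann76}: integrating a uniformly bounded, nonempty-valued, closed-graph correspondence into Euclidean space against an atomless probability measure yields nonempty, convex, compact values and a closed graph in the remaining parameters.

Let $Z$ be a compact box that contains all values of $\Phi$. On $\mathcal P\times[0,2]^B\times Z$, consider the correspondence
\[
(\nu,\zeta,(\bar x,\bar y,\bar\beta))\ \mapsto\ \operatorname*{arg\,max}_{\nu'\in\mathcal P}\sum_b\nu'_b\bar y_b\ \times\ \operatorname*{arg\,max}_{\zeta'\in[0,2]^B}\sum_b\zeta'_b(\bar x_b-1)\ \times\ \Psi(\nu,\zeta).
\]
By Kakutani's theorem it has a fixed point. Let $(x(\omega),y(\omega),\beta(\omega))$ be a selection with integral $(\bar x,\bar y,\bar\beta)$, and define $F_\omega(b)=\nu_bx_b(\omega)$.

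We claim that $\bar x_b=1$ whenever $\nu_b>0$. If not, then $\sum_b\nu_b\bar x_b=1$ implies that $\bar x_b>1>\bar x_{b'}$ for some $b$ and $b'$. Thus $\zeta_b=2$ and $\zeta_{b'}=0$. But $u_b-2\leq u_{b'}$, so $x_b(\omega)\leq x_{b'}(\omega)$ in every state, a contradiction. Hence $\bar F=\nu$.

\paragraph{Step 3.} Verify that $F$ is a best response to itself. Abbreviate $u_b(V(\omega),F_\omega)$ to $u_b$. Any strategy can be written, almost surely, as $F'_\omega(b)=\nu'_bx'_b(\omega)$, where $\nu'\in\mathcal P$, $x'_b\geq0$, $\E[x'_b]=1$, and $\sum_b\nu'_bx'_b=1$. By the definition of $f^*$, its payoff satisfies
\begin{align*}
\sum_b\nu'_b\,\E\left[u_bx'_b-f(x'_b)\right]&\leq\sum_b\nu'_b\,\E\left[f^*(u_b-\zeta_b-\beta)+(\zeta_b+\beta)x'_b\right]\\
&=\sum_b\nu'_b\bar y_b+\bar\beta\ \leq\ \sum_b\nu_b\bar y_b+\bar\beta.
\end{align*}
Both inequalities are equalities when $F'=F$. \qed

\paragraph{Proof of Proposition \ref{prop_spending}} By Theorem \ref{thm}(i) and Lemma \ref{lem_spread}, $S=O(m^{-1/6})$. So Lemma \ref{lem_information}(ii) applies in large markets, and it bounds $nc$ below by a constant times $m^{1/3}$. By (\ref{eq_budget}), $nc\leq m\Gamma=O(m^{1/3})$. Both claims follow. \qed

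\paragraph{Proof of Proposition \ref{prop_power}} Here $w$ is bounded away from zero. We write $K_1,K_2,\dots$ for positive constants that depend only on this bound, $\alpha$, and $\ell$.

\paragraph{Step 1.} Prove the upper bound. The likelihood ratios of $\Pi_{\kappa,\tau}$ are within $\tau$ of one, so $C(\Pi_{\kappa,\tau})\leq\tau^\alpha$. Take $\tau=\Gamma^{1/\alpha}/2$ in (\ref{eq_anycost}), or let $\tau\to0$ if $\Gamma=0$. Since $\Gamma\leq1$, this gives $s^2\leq K_1(\Gamma^{1-1/\alpha}+\Delta^2)$. Either $s\leq16/\sqrt m$, or (\ref{eq_feedback}) holds. In the latter case, $s\leq K_2\Delta$ or $s^{\alpha+1}\leq K_3m^{-(\alpha-1)/2}$. In all cases, $s=O(m^{-\gamma})$.

\paragraph{Step 2.} Prove the lower bound. If $S=0$, then $c=0$ by Lemma \ref{lem_rent}, so bids are independent of the state and $s^2\geq\mathrm{Var}(V)$, a contradiction. Suppose that $m\geq16$ and $0<S\leq\min\{1/128,\ell/352\}$. Put $D_\omega=D_f(F_\omega\,\|\,\bar F)$, so that $\E[D_\omega]\leq c\leq32aS$. The set
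\[
\Omega_0=\{\omega:S_\omega\leq2S\text{ and }D_\omega\leq128aS\}
\]
has probability at least $1/2$. For $\omega\in\Omega_0$ and any event $E$, Jensen's inequality gives
\begin{equation}\label{eq_power}
|F_\omega(E)-\bar F(E)|^\alpha\leq D_\omega\,\bar F(E)^{\alpha-1}.
\end{equation}
Define $r$ and $I_\omega$ as in the proof of Lemma \ref{lem_information}, so that $F_\omega(I_\omega)>2a$. Since $D_\omega\leq a$, (\ref{eq_power}) rules out $\bar F(I_\omega)<a$. Step 2 of that proof therefore applies without change and yields (\ref{eq_J})--(\ref{eq_cross}). Applying (\ref{eq_power}) at $\omega_1$ and $\omega_J$, we get
\[
\frac{a\ell}{176S}\leq\bar G(p)-\bar G(p')\leq2(128aS)^{1/\alpha}.
\]
Thus $S^{\alpha+1}\geq K_4a^{\alpha-1}$. We conclude that $S\geq K_5m^{-\gamma}$ whenever $m\geq16$, whether or not $S$ satisfies the bound assumed above. Since $\gamma<1/2$ and $s\geq S/2-16/\sqrt m$, the result follows. \qed

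\section{General costs and asymmetric equilibria}\label{sec_appendix_extensions}

\paragraph{Proof of Proposition \ref{prop_general}} Part (i): By Lemma \ref{lem_spread}, $\Gamma\leq32/\sqrt m\to0$, and $\delta_g\to0$ by uniform continuity. In (\ref{eq_key}), take the upper limit along the sequence and then let $\tau\to0$. This gives $\E[(V-Y)(g(V)-g(Y))]\to0$. The integrand is nonnegative. By compactness and strict monotonicity of $g$, it is bounded away from zero on $\{|V-Y|\geq\epsilon\}$ for each $\epsilon>0$. Hence $V-Y\to0$ in probability. Since $\E|Y-P|\leq\Gamma$, we get $s\to0$.

\medskip
\noindent Part (ii): Since $h^2\leq2\TV$, Assumption \ref{assm}(ii) holds with $\lambda/2$ in place of $\lambda$. By (\ref{eq_small}), $s$ is bounded away from zero on every bounded range of $m$. Since $s\geq S/2-16/\sqrt m$, it remains to bound $S$ away from zero for $m\geq16$.

Choose $v_-<v_+$ and $\rho>0$ such that $\{V\leq v_-\}$ and $\{V\geq v_+\}$ each have probability at least $\rho$. By Markov's inequality, these events contain states $\omega_-$ and $\omega_+$, respectively, at which $S_\omega^2\leq3S^2/\rho$ and $\TV(F_\omega,\bar F)\leq3T(F)/\rho$. If $11\sqrt{3/\rho}\,S>(v_+-v_-)/2$, we are done. Otherwise, let $p=(v_-+v_+)/2$. By (\ref{eq_window}), $G_{\omega_-}(p)<\kappa-a$ and $G_{\omega_+}(p)>\kappa+a$. Since $T(F)\leq c/\lambda\leq32aS/\lambda$,
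\[
2a<G_{\omega_+}(p)-G_{\omega_-}(p)\leq\frac{6T(F)}{\rho}\leq\frac{192aS}{\lambda\rho},
\]
so $S>\lambda\rho/96$. \qed

\paragraph{Proof of Proposition \ref{prop_nash}} Define $P$, $Q$, and each bidder's $Y$ and $R$ using the realized supply. The gaps between consecutive bids sum to at most one, and $\tilde k$ is independent of the bids. Hence $\Gamma\leq\max_j\Prob(\tilde k=j)\leq\xi$.

The bidders' average payoff is at most $\E[(\tilde k/n)(V-P)]$. Take a bidder whose payoff $U$ is no greater than the average. Since $P\leq Y\leq Q$,
\[
U\leq\kappa\E[V-P]+\E\left|\frac{\tilde k}{n}-\kappa\right|\leq\kappa\E[R]+\Gamma+\E\left|\frac{\tilde k}{n}-\kappa\right|\leq\kappa\E[R]+w\xi.
\]
The proof of Lemma \ref{lem_deviation} used $\Gamma$ only through two facts: no deviation of the chosen bidder earns more than $\kappa\E[R]+w\Gamma$, and $\E[Q-P]\leq\Gamma$. Both hold here with $\xi$ in place of $\Gamma$, and so does (\ref{eq_error}). \qed

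\end{document}
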